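\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem,microtype}

\newcommand{\Hc}{\mathcal H}
\newcommand{\En}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\title[Quotients of $p$-harmonic functions]{H\"older continuity of quotients of $p$-harmonic functions on uniform domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the quotient of two positive $p$-harmonic functions that vanish on part of the boundary of a uniform domain in $\R^n$ with the capacity density condition. All non-tangentially accessible domains are included. In $\R^3$ we prove that the quotient is H\"older continuous up to the boundary for every $p\ge3$, which extends the theorem of Jerison and Kenig to these exponents. The same holds for $n=2<p$ and for $n=p=4$. In every dimension $n\ge3$ we obtain a uniform modulus of continuity for all $p$ above a threshold strictly smaller than $n$. No lower bound on the gradient is required. As part of the proof, we show that $p$-harmonic functions in $\R^3$ belong to $W^{2,2}_{\mathrm{loc}}$ for every $p$.
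\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Two positive harmonic functions that vanish on the same part of a sufficiently good boundary decay there at the same rate, and their quotient is H\"older continuous. The first assertion is the boundary Harnack principle (BHP), due to Ancona \cite{An78}, Dahlberg \cite{D77}, and Wu \cite{W78} in Lipschitz domains. Both assertions were proved by Jerison and Kenig \cite{JK82} in non-tangentially accessible (NTA) domains, and by Aikawa \cite{A01} in uniform domains. Hara \cite{H1} recently derived them from axioms that also cover Pucci operators. In these works the H\"older estimate comes from applying the comparison repeatedly to differences $u-tv$.

For the $p$-Laplace equation $\dv(|\nabla u|^{p-2}\nabla u)=0$, such a difference solves an equation that degenerates at critical points. No Harnack inequality is known for it, and even the strong comparison principle is open for $n\ge3$. Lewis and Nystr\"om proved the BHP and the H\"older estimate in Lipschitz domains \cite{LN07,LN10}, in certain Reifenberg flat and Ahlfors regular NTA domains \cite{LN08}, and near flat sets of higher codimension \cite{LN18}. Their method rests on showing that $|\nabla u|$ is comparable to $u/\operatorname{dist}(\cdot,\partial D)$ near the boundary. In a general NTA domain, however, critical points may accumulate at the boundary. Hara \cite{H2} has now proved the BHP for $p$-harmonic functions on every uniform domain. He also shows that, in the wider class of monotone operators covered by his argument, the quotient may have no boundary limit. To our knowledge, continuity of the quotient in general NTA domains of dimension $n\ge3$ is not in the literature for any $p\ne2$.

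We approach this question by combining two kinds of estimates.
\begin{enumerate}[label=(\arabic*)]
\item \emph{Second-order interior estimates.} Manfredi and Weitsman \cite{MW88} showed that $p$-harmonic functions belong to $W^{2,2}_{\mathrm{loc}}$ if $1<p<3+2/(n-2)$. Weighted versions for all $p$ are due to Dong, Peng, Zhang, and Zhou \cite{DPZZ20} and Sarsa \cite{Sa22}. The special role of the range $p\ge n$ was exploited by Akman, Lewis, and Vogel \cite{ALV}.
\item \emph{Topology of level sets.} Stern \cite{St22} combined the Bochner formula with the Gauss--Bonnet theorem on level surfaces of harmonic maps. For $p$-capacitary potentials on three-manifolds, see \cite{AMMO}. We use a local version of this idea.
\end{enumerate}

Our main result, Theorem~\ref{thm:holder}, is the estimate
\[
 \left|\log\frac{u(x)}{v(x)}-\log\frac{u(y)}{v(y)}\right|\le C\left(\frac{|x-y|}{r}\right)^\alpha,\qquad x,y\in D\cap B(\xi,r),
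\]
on uniform domains with the capacity density condition. It holds for $n=3$ and every $p\ge3$, for $n=2<p$, and for $n=p=4$. Theorem~\ref{thm:modulus} gives a uniform modulus of continuity for $p\ge n$ in every dimension. For $n\ge3$, both theorems persist for $p$ slightly below $n$. In the conformal case $p=n$ we deduce that the Martin function at each boundary point is unique (Corollary~\ref{cor:martin}). We also remove the restriction $p<5$ from the theorem of Manfredi and Weitsman in $\R^3$ (Theorem~\ref{thm:W22}).

The proof is an iteration of De Giorgi type for $w=\log(u/v)$. It descends through the level sets of $u$, as in the box argument of Bass and Burdzy \cite{BB91}, and raises the truncation level at each step, as in \cite{KM94}. Quotient test functions and the Picone identity are used for the $p$-Laplacian in \cite{H2}, from which we take the boundedness of $w$. The new difficulty is that the constants must not deteriorate as the oscillation of $w$ tends to zero, while the limiting linear equation gives no pointwise control where $\nabla u$ is small. We therefore shrink an interval that contains the values of $w$ only up to an error in energy, and pass to pointwise bounds once, at the end.

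Section~\ref{sec:setting} fixes the assumptions. Section~\ref{sec:interior} contains the second-order estimates, and Section~\ref{sec:energy} the energy estimates for $w$. Section~\ref{sec:critical} shows that the critical set cannot divide the domain into independent parts. The main theorems are stated and proved in Section~\ref{sec:boundary}. Section~\ref{sec:limits} describes the exponents that we do not reach.

\section{Setting and standard estimates}\label{sec:setting}

Let $n\ge2$ and $2<p<\infty$. Let $D\subsetneq\R^n$ be a domain, and write $\delta(x)=\operatorname{dist}(x,\R^n\setminus D)$ and $B_R=B(0,R)$. We assume two conditions with a constant $A\ge1$.

\paragraph{Uniformity.} Any $x,y\in D$ are joined in $D$ by a curve of length at most $A|x-y|$ such that, at each of its points $z$, the shorter of the two subarcs has length at most $A\delta(z)$.

\paragraph{Capacity density.} For $\xi\in\partial D$ and $0<r<\diam D$,
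\[
 \operatorname{cap}_p\bigl(\overline{B(\xi,r)}\setminus D,\,B(\xi,2r)\bigr)\ge A^{-1}r^{n-p}.
\]

Every NTA domain satisfies both conditions, and the second is automatic for $p>n$. Constants that depend only on $n,p,A$ are called structural and are denoted by $c$ and $C$. By uniformity, every ball of radius $R<\diam D$ centered in $\overline D$ contains a point with $\delta\ge cR$. Along a uniform curve from $x$ to $y$ one has $\delta\ge c\min\{\delta(x),\delta(y)\}$.

For a ball $B$, let $\Hc(B)$ be the set of continuous functions on $B$ that are positive and $p$-harmonic in $D\cap B$ and vanish on $B\setminus D$. They are weak subsolutions in $B$. We use the basic theory in \cite{HKM} and the interior $C^{1,\alpha}$ estimates of \cite{DB83,Le83}.

\begin{lemma}[Known boundary estimates]\label{lem:known}
There are structural $K\ge16$ and $\beta\in(0,1)$ with the following property. Let $0\in\partial D$, $0<R<\diam D/K$, and $u,v\in\Hc(B_{KR})$. Put $M(r)=\sup_{B_r}u$. Then $M(4R)\le KM(R)$ and, for $x,y\in D\cap B_R$ and $s>0$,
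\begin{gather}
 K^{-1}\Bigl(\frac{\delta(x)}R\Bigr)^{1/\beta}\le\frac{u(x)}{M(R)}\le K\Bigl(\frac{\delta(x)}R\Bigr)^{\beta},\qquad
 |\nabla u(x)|\le K\frac{u(x)}{\delta(x)},\label{eq:power}\\
 |D\cap B_R\cap\{\delta<s\}|\le K(s/R)^\beta R^n,\label{eq:layer}\\
 u(x)/v(x)\le K\,u(y)/v(y).\label{eq:bhp}
\end{gather}
\end{lemma}

The doubling of $M$ and the lower bound in \eqref{eq:power} follow from Harnack chains and the Carleson estimate \cite{AS05}; see also \cite[Sections~2--4]{H2}. The upper bound is the boundary H\"older estimate under capacity density \cite[Chapter~6]{HKM}, and the gradient bound is an interior estimate. For \eqref{eq:layer} see \cite[Lemma~3.4]{H1}. Inequality \eqref{eq:bhp} is \cite[Theorem~1]{H2}. The exponent $\beta$ comes from $A$ and the constants in Moser's iteration, so one value serves for all $p$ in a bounded subset of $(2,\infty)$.

Put $V(R)=M(R)^pR^{n-p}$, $\gamma=\beta^2/2$, and $\kappa=\gamma/(4p)$. For $0<r\le R$ and $t>0$, the lemma gives
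\begin{gather}
 c(r/R)^{1/\beta}\le M(r)/M(R)\le C(r/R)^\beta,\label{eq:M}\\
 |D\cap B_R\cap\{u\le tM(R)\}|\le Ct^{2\gamma}R^n,\label{eq:thin}\\
 cV(R)\le\int_{B_R}|\nabla u|^p\le CV(R),\qquad
 \int_{B_R\cap\{u\le tM(R)\}}|\nabla u|^p\le CtV(R).\label{eq:grad}
\end{gather}
In \eqref{eq:grad}, the first bound follows from \eqref{eq:power} and the Poincar\'e inequality, and the second is the Caccioppoli inequality. For the third, test the equation with $\eta\min\{u,tM(R)\}$, where $\eta$ is a cutoff for $B_R$ in $B_{2R}$.

\paragraph{Range of exponents.} From Section~\ref{sec:energy} on we assume
\begin{equation}\label{eq:range}
 n-p\le\beta\kappa/2 .
\end{equation}
This holds for every $p\ge n$. For $n\ge3$ it holds for all $p>p_0$, with some $p_0=p_0(n,A)<n$.

\section{Second-order interior estimates}\label{sec:interior}

In this section $u$ is $p$-harmonic in an arbitrary open set $\Omega$. On a smooth open set $\Omega'\Subset\Omega$, let $u_\varepsilon$ solve
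\[
 \dv\bigl((|\nabla u_\varepsilon|^2+\varepsilon)^{(p-2)/2}\nabla u_\varepsilon\bigr)=0
\]
with boundary values $u$. Then $u_\varepsilon$ is smooth, and $u_\varepsilon\to u$ in $C^1_{\mathrm{loc}}(\Omega')$ as $\varepsilon\downarrow0$ \cite{DB83,Le83}. Put
\[
 G=|\nabla u_\varepsilon|,\qquad \varrho=(G^2+\varepsilon)^{1/2},\qquad s=G^2/\varrho^2,\qquad \theta=1+(p-2)s .
\]
Where $G>0$, let $\nu=\nabla u_\varepsilon/G$ and decompose
\[
 D^2u_\varepsilon=P+Y\otimes\nu+\nu\otimes Y+N\,\nu\otimes\nu,\qquad P\nu=0,\quad Y\cdot\nu=0 .
\]
The equation reads $\tr P=-\theta N$, and $\nabla G=Y+N\nu$. Set $Q=|Y|^2+\theta N^2\ge|\nabla G|^2$. The smooth vector field
\[
 Z=D^2u_\varepsilon\nabla u_\varepsilon-\Delta u_\varepsilon\nabla u_\varepsilon=G(Y+\theta N\nu)
\]
satisfies $|Z|\le(p-1)G|\nabla G|$, $Z\cdot\nabla G=GQ$, and $\dv Z=|D^2u_\varepsilon|^2-(\Delta u_\varepsilon)^2$. Hence, for a smooth even function $\varphi$,
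\begin{equation}\label{eq:identity}
 \dv(\varphi(G)Z)=\varphi(G)\bigl(|P|^2-\theta^2N^2\bigr)+\bigl(2\varphi(G)+G\varphi'(G)\bigr)Q .
\end{equation}
Almost everywhere on $\{G=0\}$, both $D^2u_\varepsilon$ and the left side vanish. Integrals involving $P$, $Y$, $N$, or $1/G$ are taken over $\{G>0\}$.

The next estimate is contained in \cite{DPZZ20,Sa22}. We give the proof because the form of the right side matters.

\begin{lemma}[Powers of the gradient as multipliers]\label{lem:multiplier}
Let $m>m_0:=(p-1)(n-2)/(n-1)$. For every Lipschitz function $\Psi$ with compact support in $\Omega$,
\[
 \int\bigl|\nabla(|\nabla u|^{m/2}\Psi)\bigr|^2\le C(n,p,m)\int|\nabla u|^m|\nabla\Psi|^2 .
\]
\end{lemma}
\begin{proof}
Take $\varphi(G)=\varrho^{m-2}$. Since $|P|^2\ge\theta^2N^2/(n-1)$ and $\theta N^2\le Q$, the right side of \eqref{eq:identity} is at least
\[
 \varrho^{m-2}Q\Bigl(2+(m-2)s-\frac{n-2}{n-1}\,\theta\Bigr).
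\]
The last factor is affine in $s\in[0,1]$. It is positive at $s=0$ and equals $m-m_0$ at $s=1$. Multiply by $\Psi^2$, integrate by parts, and use Young's inequality to obtain
\[
 \int\varrho^{m-2}|\nabla G|^2\Psi^2\le C\int\varrho^m|\nabla\Psi|^2 .
\]
As $|\nabla\varrho|\le|\nabla G|$, the assertion holds with $\varrho$ in place of $|\nabla u|$. Let $\varepsilon\downarrow0$.
\end{proof}

For $n=3$ and $p\ge5$ we have $m_0\ge2$, and the pointwise argument no longer bounds second derivatives without a weight. The negative term in \eqref{eq:identity} is then a multiple of the Gauss curvature of the level surfaces, and topology controls its integral.

\begin{theorem}[Second derivatives in dimension three]\label{thm:W22}
Let $u$ be $p$-harmonic in a neighborhood of $\overline{B_2}\subset\R^3$. Then $u\in W^{2,2}(B_1)$, and
\[
 \int_{B_1\cap\{\nabla u\ne0\}}\frac{|D^2u|^2}{|\nabla u|}\le C(p)\int_{B_2}|\nabla u| .
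\]
\end{theorem}
\begin{proof}
For $1\le r\le2$ put $H(r)=\int_{\partial B_r}(|D^2u_\varepsilon|+G)$ and $I(r)=\int_{B_r}|D^2u_\varepsilon|^2/G$.

Take $\varphi(G)=(G^2+\lambda)^{-1/2}$ with $\lambda>0$. Then $2\varphi+G\varphi'\ge\varphi$, so \eqref{eq:identity} gives
\[
 \int_{B_r}\varphi(G)\bigl(Q+|P|^2-\theta^2N^2\bigr)\le CH(r).
\]
Where $\theta\le3/2$, the inequality $|P|^2\ge\theta^2N^2/2$ yields
\[
 Q+|P|^2-\theta^2N^2\ge|Y|^2+\tfrac14|P|^2+\theta\bigl(1-\tfrac58\theta\bigr)N^2\ge c|D^2u_\varepsilon|^2 .
\]
Where $\theta>3/2$, we have $G\ge c\sqrt\varepsilon$. Let $\lambda\downarrow0$, using monotone convergence on the first set and dominated convergence on the second. We find that $I(2)<\infty$ and
\begin{equation}\label{eq:first}
 \int_{B_r}\frac{Q+|P|^2-\theta^2N^2}{G}\le CH(r).
\end{equation}

Let $\mathcal K$ be the Gauss curvature of the level surfaces. Their second fundamental form is $P/G$, so $|P|^2-\theta^2N^2=-2G^2\mathcal K$. By Sard's theorem, almost every $t$ is a regular value of $u_\varepsilon$ and of its restriction $\tilde u$ to $\partial B_r$. For such $t$, the set $\Sigma_t=\overline{B_r}\cap\{u_\varepsilon=t\}$ is a smooth compact surface with boundary. It has no closed component: by the maximum principle, $u_\varepsilon$ would be constant in the enclosed region. Hence its Euler characteristic is at most the number of its boundary curves.

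Let $k$ be the curvature of these curves in $\R^3$. By Fenchel's theorem, each has total curvature at least $2\pi$. The geodesic curvature is bounded by $k$ in absolute value, so the Gauss--Bonnet theorem gives
\[
 \int_{\Sigma_t}\mathcal K\le2\int_{\partial\Sigma_t}k .
\]
A level curve of $\tilde u$ satisfies $k\,|\nabla\tilde u|\le C(|D^2u_\varepsilon|+G)$. The function $G\mathcal K$ is integrable because $I(2)<\infty$. The coarea formula in $B_r$ and on $\partial B_r$ therefore yields
\[
 \int_{B_r}G\mathcal K\le2\int_{\partial B_r}k\,|\nabla\tilde u|\le CH(r).
\]
With \eqref{eq:first}, this gives $\int_{B_r}Q/G\le CH(r)$. Since $\theta^2N^2\le(p-1)Q$, a second use of \eqref{eq:first} bounds $\int_{B_r}|P|^2/G$. Thus $I(r)\le CH(r)$, with $C=C(p)$.

For $1\le r<r'\le2$, integrate over $(r,r')$ and apply the Cauchy--Schwarz and Young inequalities:
\[
 I(r)\le\frac{C}{r'-r}\int_{B_{r'}}(|D^2u_\varepsilon|+G)\le\frac12I(r')+\frac{C}{(r'-r)^2}\int_{B_2}G .
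\]
Iteration along $r_j=2-(3/4)^j$ gives $I(1)\le C\int_{B_2}G$. The gradients are uniformly bounded, so $u_\varepsilon$ is bounded in $W^{2,2}(B_1)$. Weak lower semicontinuity completes the proof.
\end{proof}

Together with \cite{MW88}, this shows that $p$-harmonic functions in $\R^3$ are in $W^{2,2}_{\mathrm{loc}}$ for all $1<p<\infty$. The planar case is known, and also follows by adding a variable.

\section{Energy estimates for the quotient}\label{sec:energy}

Let $0\in\partial D$, $0<R_0<\diam D/K$, and $u,v\in\Hc(B_{KR_0})$. By \eqref{eq:bhp}, we may multiply $v$ by a constant so that $K^{-1}\le u/v\le K$ in $D\cap B_{R_0}$. All radii below are assumed to be at most $R_0$, and sets defined by inequalities are understood to be intersected with $D$. Replacing $u,v$ by $u(R\,\cdot)/M(R)$ and $v(R\,\cdot)/M(R)$ turns a radius $R$ into the radius $1$ and gives $M(1)=1$. We then say that the pair is \emph{normalized}.

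Define
\begin{gather*}
 w=\log(u/v),\qquad \Gamma=|\nabla\log u|+|\nabla\log v|,\\
 \omega=u^p\Gamma^{p-2},\qquad d\mu=u^p\Gamma^p\,dx,\qquad \En(\Psi;E)=\int_{D\cap E}\omega|\nabla\Psi|^2 .
\end{gather*}
We omit $E$ when it is the whole ball $B_{R_0}$. The density of $\mu$ is comparable to $|\nabla u|^p+|\nabla v|^p$, and $|\nabla w|\le\Gamma\le C/\delta$. By \eqref{eq:grad} and H\"older's inequality,
\begin{equation}\label{eq:omega}
 \mu(B_R)\le CV(R),\qquad \int_E\omega\le\mu(E)^{1-2/p}\Bigl(\int_Eu^p\Bigr)^{2/p}.
\end{equation}
In particular, $\int_{B_R}\omega\le CR^2V(R)$.

A \emph{test function} is a bounded, locally Lipschitz function on $D\cap B_{R_0}$ that has finite energy $\En$ and vanishes outside a compact subset of $B_{R_0}$. It need not vanish on $\partial D$. Fix a smooth $\zeta:[0,\infty)\to[0,1]$ with $\zeta=1$ on $[0,1/2]$ and $\zeta=0$ on $[1,\infty)$. Then
\begin{equation}\label{eq:vertical}
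 \omega|\nabla(\zeta(u/t))|^2\,dx\le C\,\mathbf 1_{\{t/2<u<t\}}\,d\mu .
\end{equation}

\begin{lemma}[Differential inequality]\label{lem:equation}
Let $h=\lambda w+\lambda'$, with $\lambda,\lambda'\in\R$. There is a vector field $X$ such that
\[
 X\cdot\nabla h\ge c\,\omega|\nabla h|^2,\qquad |X|\le C\omega|\nabla h|,\qquad \int X\cdot\nabla\varphi\le0
\]
for every nonnegative test function $\varphi$.
\end{lemma}
\begin{proof}
Since $u$ and $v$ are comparable, we may interchange them, and it suffices to treat $h=w$. Write $a(\xi)=|\xi|^{p-2}\xi$, $f=\log u$, and $g=\log v$. Put $X=u^p(a(\nabla f)-a(\nabla g))$. The two pointwise bounds are the standard inequalities for $a$.

Suppose first that $\varphi$ has compact support in $D\cap B_{R_0}$. Test the equation for $u$ with $u\varphi$ and the equation for $v$ with $u^pv^{1-p}\varphi$. Subtraction and Young's inequality give
\[
 \int X\cdot\nabla\varphi=-\int u^p\bigl(|\nabla f|^p-p\,a(\nabla g)\cdot\nabla f+(p-1)|\nabla g|^p\bigr)\varphi\le0 .
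\]
In general, apply this to $(1-\zeta(u/t))\varphi$. The term containing the derivative of $\zeta$ is at most $C\|\varphi\|_\infty\,\mu(B_{R_0}\cap\{u<t\})$, which tends to zero with $t$.
\end{proof}

\begin{lemma}[Hardy and Sobolev inequalities]\label{lem:sobolev}
Every test function $\Psi$ satisfies
\begin{equation}\label{eq:hardy}
 \int\Psi^2\,d\mu\le C\En(\Psi).
\end{equation}
Let the pair be normalized, let $0<t\le1$, and suppose that $\Psi$ vanishes outside $B_{3/2}\cap\{t/4\le u\le2t\}$. Then, with $q=2p/(p-2+\beta\kappa)$,
\begin{equation}\label{eq:sobolev}
 \Bigl(t^{-p}\int|\Psi|^q\,d\mu\Bigr)^{2/q}\le Ct^{-p-\kappa}\En(\Psi).
\end{equation}
\end{lemma}
\begin{proof}
Test the equation for $u$ with $(u-s)_+\Psi^2$, apply the Cauchy--Schwarz inequality, and let $s\downarrow0$. This gives $\int|\nabla u|^p\Psi^2\le4\int u^2|\nabla u|^{p-2}|\nabla\Psi|^2$. Adding the same estimate for $v$ proves \eqref{eq:hardy}.

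Put $m=p-2+\beta\kappa$, so that $q=2p/m$. We have
\[
 m_0=p-2+\frac{n-p}{n-1},\qquad \frac{p(n-2)}n=p-2+\frac{2(n-p)}n .
\]
By \eqref{eq:range}, $m$ exceeds both numbers. Thus Lemma~\ref{lem:multiplier} applies, and $W^{1,2}_0(B_2)$ embeds in $L^q$. On the support of $\Psi$, \eqref{eq:power} gives $\delta\ge ct^{1/\beta}$. Hence $g=|\nabla u|/t$ satisfies $g\le Ct^{-1/\beta}$ and $g^{p-2}\le Ct^{-p}\omega$ there. It follows that
\[
 \Bigl(\int g^p|\Psi|^q\Bigr)^{2/q}=\|g^{m/2}\Psi\|_{L^q}^2\le C\int g^m|\nabla\Psi|^2\le Ct^{-p-\kappa}\En(\Psi).
\]
The same holds for $g=|\nabla v|/t$.
\end{proof}

The next lemma replaces the first lemma of De Giorgi. Its constants do not depend on $\lambda$.

\begin{lemma}[Small density implies decay of energy]\label{lem:density}
There is a structural $\sigma>0$ with the following property. Let the pair be normalized, let $h=\lambda w+\lambda'$, and let $\psi$ be locally Lipschitz in $D\cap B_2$, with $h-\psi\le1$. Let $0\le t_*\le1$, and suppose that
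\[
 \mu(B_2\cap\{h>\psi\})\le\sigma,\qquad
 \En(\psi;B_2\cap\{u\le t\})\le\sigma t^{p+\gamma}\quad\text{for all }t>t_*.
\]
Then
\[
 \En\bigl((h-\psi-\tfrac12)_+;B_1\cap\{u\le t\}\bigr)\le Ct^{p+\gamma}\quad\text{for all }t>t_*.
\]
\end{lemma}
\begin{proof}
Let $t_0\in(0,1)$ be a small structural number, and set $\sigma=t_0^{p+2\gamma}$. Put $t_j=2^{-j}t_0$, $k_0=0$, and $k_j=k_{j-1}+t_j^\kappa$. For $t_0$ small, all $k_j$ are at most $1/2$. Define
\begin{gather*}
 f_j=\bigl(h-\psi-2(|x|-1)_+-k_j\bigr)_+,\qquad \zeta_j=\zeta(u/t_j),\\
 E_j=\{f_j>0\}\cap\{u<t_j\},\qquad y_j=\En(\zeta_jf_j).
\end{gather*}
Then $0\le f_j\le1$, and $f_j$ vanishes outside $B_{3/2}$. Apply Lemma~\ref{lem:equation} with $\varphi=\zeta_j^2f_j$. If $t_j>t_*$, Young's inequality and \eqref{eq:vertical} give
\begin{equation}\label{eq:caccioppoli}
 y_j\le C\sigma t_j^{p+\gamma}+C\int_{E_j}\omega+C\int_{\{t_j/2<u<t_j\}}f_j^2\,d\mu .
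\end{equation}
We claim that $y_j\le t_j^{p+\gamma}$ as long as $t_j>t_*$. Since $\mu(E_0)\le\sigma$, estimates \eqref{eq:caccioppoli}, \eqref{eq:omega}, and \eqref{eq:thin} give $y_0\le Ct_0^{p+2\gamma}$. This proves the claim for $j=0$ if $t_0$ is small.

Assume the claim for $j-1$, and write $t=t_j$. On $E_j$ we have $\zeta_{j-1}=1$ and $f_{j-1}\ge t^\kappa$. By \eqref{eq:hardy},
\[
 \mu(E_j)\le Ct^{-2\kappa}y_{j-1}\le Ct^{p+\gamma-2\kappa}.
\]
Recall that $\gamma=4p\kappa$. By \eqref{eq:omega} and \eqref{eq:thin},
\[
 \int_{E_j}\omega\le C\,t^{(p+\gamma-2\kappa)(1-2/p)}\,t^{(p+2\gamma)2/p}\le Ct^{p+\gamma+\kappa}.
\]
Next let $\Psi=(1-\zeta_{j+1})\zeta_{j-1}f_{j-1}$. It vanishes outside $\{t/4\le u\le2t\}$, and $\Psi\ge f_j$ on $\{t/2<u<t\}$. By \eqref{eq:vertical} and \eqref{eq:hardy}, $\En(\Psi)\le Cy_{j-1}$. Since $1-2/q\ge1/p$, H\"older's inequality and \eqref{eq:sobolev} give
\[
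 \int_{\{t/2<u<t\}}f_j^2\,d\mu\le C\bigl(t^{-p}\mu(E_j)\bigr)^{1-2/q}t^{-\kappa}y_{j-1}
 \le Ct^{(\gamma-2\kappa)/p-\kappa}\,t^{p+\gamma}\le Ct^{p+\gamma+\kappa}.
\]
Therefore $y_j\le C(\sigma+t_0^\kappa)t^{p+\gamma}$, and the claim follows for $t_0$ small.

If $t_*<t\le t_0/2$, choose $j$ with $t_{j+2}<t\le t_{j+1}$. The energy in the conclusion is at most $y_j\le(4t)^{p+\gamma}$. If $t>t_0/2$, it suffices to note that Lemma~\ref{lem:equation} with $\varphi=f_0$ gives $\En(f_0)\le C\En(\psi;B_2)+C\int_{B_2}\omega\le C$.
\end{proof}

\section{Functions of small energy and the critical set}\label{sec:critical}

The weight $\omega$ may vanish on a set about which little is known. The following statement takes the place of a Poincar\'e inequality.

\begin{proposition}[Small energy forces near constancy]\label{prop:poincare}
Suppose that $n\le3$ or $p\le4$. For every $\sigma'>0$ there are $L\ge2$ and $e>0$, depending only on $\sigma',n,p,A$, with the following property. If the pair is normalized and $\chi:D\cap B_L\to[0,1]$ is locally Lipschitz with $\En(\chi;B_L)\le e$, then
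\[
 \min\Bigl\{\int_{B_2\cap\{\chi=0\}}|\nabla u|^p,\ \int_{B_2\cap\{\chi=1\}}|\nabla u|^p\Bigr\}\le\sigma' .
\]
\end{proposition}
\begin{proof}
Suppose not. Then there are counterexamples $D_j,u_j,\chi_j$ with $L_j\to\infty$ and
\begin{equation}\label{eq:zeroenergy}
 \int_{D_j\cap B_{L_j}}u_j^2|\nabla u_j|^{p-2}|\nabla\chi_j|^2\longrightarrow0 .
\end{equation}
By \eqref{eq:power} and \eqref{eq:M}, a subsequence of $u_j$ converges locally uniformly on $\R^n$ to a function $u$. We may assume that the distance functions also converge. By \eqref{eq:power}, their limit $\delta$ is the distance to the complement of $\Omega=\{u>0\}$. The convergence of $u_j$ is in $C^1_{\mathrm{loc}}(\Omega)$, and $u$ is $p$-harmonic in $\Omega$. Uniform curves pass to the limit, so $\Omega$ is an unbounded uniform domain. Estimates \eqref{eq:power}, \eqref{eq:M}, and \eqref{eq:thin} hold for $u$ and all $R$. In this proof, sublevel sets of $u$ are taken in all of $\R^n$.

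By \eqref{eq:zeroenergy}, after passing to a further subsequence, $\chi_j$ converges in $L^2_{\mathrm{loc}}(O)$ to a constant $c_O$ on every component $O$ of $\Omega\cap\{\nabla u\ne0\}$. We show that these constants have a common value $c_*$. The last estimate in \eqref{eq:grad} and the $C^1_{\mathrm{loc}}$ convergence then give $\int_{B_2}|\chi_j-c_*||\nabla u_j|^p\to0$, which is a contradiction.

\medskip\noindent
\emph{Step 1. The function $u$ is unbounded on every component $O$.}
The field $|\nabla u|^{p-2}\nabla u$ is continuous, belongs to $W^{1,2}_{\mathrm{loc}}(\Omega)$ \cite{BI87}, and vanishes on $\Omega\cap\partial O$. Its product with $\mathbf1_O$ is therefore a divergence-free Sobolev field in $\Omega$. Suppose that $u<t$ on $O$. Test this field with $(u-s)_+\eta^p$, where $\eta$ is a cutoff for $B_R$ in $B_{2R}$, and let $s\downarrow0$. Since $M(R)\ge cR^\beta$ for $R\ge1$, \eqref{eq:thin} gives
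\[
 \int_{O\cap B_R}|\nabla u|^p\le Ct^pR^{-p}|\Omega\cap B_{2R}\cap\{u<t\}|\le C(t)R^{n-p-2\beta\gamma}.
\]
The right side tends to zero by \eqref{eq:range}. This is impossible.

\medskip\noindent
\emph{Step 2. The set $\{u>t\}$ is connected for every $t>0$.}
Let $s_R=R^{1-\gamma}$ and $F_R=B_R\cap\{\delta\ge s_R\}$. A uniform curve between two points of $F_R$ stays in $B_{CR}\cap\{\delta\ge cs_R\}$. There \eqref{eq:power} gives $u\ge cR^{\beta-\gamma/\beta}=cR^{\beta/2}$. Also $F_R\cap F_{2R}\ne\varnothing$ for large $R$. Hence the sets $F_R$, for large dyadic $R$, all lie in one component of $\{u>t\}$.

Let $U$ be another component. The function $g=(u-t)\mathbf1_U$ is a nonnegative subsolution in $\R^n$ that vanishes on these sets. For $x\in U\cap B_{R/2}$, the ball $B(x,Cs_R)$ contains a ball of radius $s_R$ lying in $F_R$. The weak Harnack inequality gives $g(x)\le(1-c)\sup_{B(x,4Cs_R)}g$. By iteration,
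\[
 \sup_{B_{R/4}}g\le\exp(-cR^\gamma)M(R)\longrightarrow0 .
\]
Thus $U$ is empty.

\medskip\noindent
\emph{Step 3. Circulation along a closed curve.}
Let $O_1,O_2$ be distinct components. Choose a ball $B$ that meets both, and $t>\sup_Bu$. Let $W$ be the component of $\{u<t\}$ containing $B$. By Step~1, there is a path in $O_i$ from $B$ to $\{u>t\}$. Let $x_i$ be its first point with $u=t$. Since $\nabla u(x_i)\ne0$, there is a short segment $S_i\subset O_i$ through $x_i$ along which $u$ increases strictly, from a point of $W$ to a point of $\{u>t\}$.

Join the lower endpoints by a polygon in $W$. By Step~2, we can join the upper endpoints by a polygon in $\{u>t\}$. We obtain a closed polygon, which we orient so that $u$ increases on $S_1$. Choose $s>0$ such that $|u-t|>2s$ on the two joining polygons and $2s<t$. Let $F$ be smooth, with $F=0$ on $(-\infty,t-s]$ and $F=1$ on $[t+s,\infty)$.

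Let $J$ be a mollification of the tangent vector measure of the closed polygon. If the radius of mollification is small, then $\nabla F(u_j)\cdot J$ is supported in a fixed compact subset of $O_1\cup O_2$ for large $j$, and
\begin{equation}\label{eq:circulation}
 \int_{O_1}\nabla F(u)\cdot J=1,\qquad\int_{O_2}\nabla F(u)\cdot J=-1 .
\end{equation}
The polygon bounds a cone in $\R^n$. Mollifying this cone gives a smooth, compactly supported, antisymmetric matrix field $(S_{kl})$ with $J_k=\sum_l\partial_lS_{kl}$.

Suppose that $n\le3$. By Theorem~\ref{thm:W22}, the continuous field $\nabla F(u)$ belongs to $W^{1,1}_{\mathrm{loc}}(\R^n)$. It vanishes on $\partial O_1$. Hence $\mathbf1_{O_1}\nabla F(u)$ is a Sobolev field with the symmetric derivative $\mathbf1_{O_1}D^2F(u)$. Its integral against $J$ is zero, contrary to \eqref{eq:circulation}. So there is only one component.

Suppose that $p\le4$. On the support of $(S_{kl})$, the fields $\nabla F(u_j)$ vanish outside a fixed compact set $E\subset\Omega$ for large $j$. By antisymmetry,
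\[
 \int\chi_j\nabla F(u_j)\cdot J=-\sum_{k,l}\int S_{kl}\,\partial_kF(u_j)\,\partial_l\chi_j .
\]
On $E$ we have $|\nabla u_j|^2\le C(E)\,u_j^2|\nabla u_j|^{p-2}$, because $p\le4$. The right side therefore tends to zero by \eqref{eq:zeroenergy}. The left side tends to $c_{O_1}-c_{O_2}$ by \eqref{eq:circulation}.
\end{proof}

\section{Boundary regularity of quotients}\label{sec:boundary}

\subsection{Hypotheses and main results}
Let $D$ be a uniform domain with the capacity density condition, and let $p>2$ satisfy \eqref{eq:range}. Recall that every $p\ge n$ is allowed. Put $\Lambda=K+2$.

\begin{theorem}[H\"older continuity of the quotient]\label{thm:holder}
Suppose that $n\le3$ or $p\le4$. There are $C\ge1$ and $\alpha\in(0,1)$, depending only on $n,p,A$, with the following property. Let $\xi\in\partial D$, $0<r<\diam D/\Lambda$, and $u,v\in\Hc(B(\xi,\Lambda r))$. Then, for all $x,y\in D\cap B(\xi,r)$,
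\begin{equation}\label{eq:holder}
 \left|\log\frac{u(x)}{v(x)}-\log\frac{u(y)}{v(y)}\right|\le C\left(\frac{|x-y|}r\right)^\alpha .
\end{equation}
\end{theorem}

\begin{theorem}[Uniform continuity in every dimension]\label{thm:modulus}
Without the assumption that $n\le3$ or $p\le4$, inequality \eqref{eq:holder} holds with right side $\varpi(|x-y|/r)$. Here $\varpi$ is a nondecreasing function that depends only on $n,p,A$ and satisfies $\varpi(0+)=0$.
\end{theorem}

\subsection{Intervals with small tails}
We keep the notation of Section~\ref{sec:energy}. Let $I=[a,b]$ be an interval of length $\ell=|I|$, with $0<\ell\le2\log K$. Define its \emph{tail} at the radius $R$ by
\[
 T(I,R)^2=\sup_{t>0}\frac{\En\bigl(w;B_R\cap\{u\le tM(R)\}\cap\{w\notin I\}\bigr)}{t^{p+\gamma}\,V(R)} .
\]
This quantity is invariant under normalization. For $I_0=[-\log K,\log K]$ we have $T(I_0,R_0)=0$. For $r\le R$, the definition gives
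\[
 T(I,r)^2\le\Bigl(\frac{M(r)}{M(R)}\Bigr)^\gamma\Bigl(\frac rR\Bigr)^{p-n}T(I,R)^2 .
\]
Hence, by \eqref{eq:M} and \eqref{eq:range}, the tail decays as the radius decreases:
\begin{equation}\label{eq:taildecay}
 T(I,r)\le C(r/R)^{\beta\gamma/4}\,T(I,R).
\end{equation}
In what follows, $z$ denotes either of the functions $(b-w)/\ell$ and $(w-a)/\ell$. Their sum is one, and $\{z<0\}\subset\{w\notin I\}$.

\begin{lemma}[Logarithmic estimate]\label{lem:log}
If $0<\varepsilon\le1$ and $T(I,2R)\le\varepsilon\ell$, then
\begin{equation}\label{eq:log}
 \En\bigl(\log(z_++\varepsilon);B_R\bigr)\le CV(R).
\end{equation}
Moreover, for $\lambda>2\varepsilon$ there is a locally Lipschitz function $\chi_{\varepsilon,\lambda}$ with values in $[0,1]$ that equals one on $\{z\le\varepsilon\}$, vanishes on $\{z\ge\lambda\}$, and satisfies
\begin{equation}\label{eq:chi}
 \En(\chi_{\varepsilon,\lambda};B_R)\le CV(R)\bigl(\log(\lambda/2\varepsilon)\bigr)^{-2}.
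\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:equation} with $h=-z$ and $\varphi=\eta^2/(z_++\varepsilon)$, where $\eta$ is a cutoff for $B_R$ in $B_{2R}$. Young's inequality gives
\[
 \int_{\{z>0\}}\frac{\eta^2\omega|\nabla z|^2}{(z+\varepsilon)^2}\le C\int\omega|\nabla\eta|^2+C\varepsilon^{-2}\En(z;B_{2R}\cap\{z<0\})\le CV(R).
\]
For the second assertion, truncate $\log(\lambda/(z_++\varepsilon))/\log(\lambda/2\varepsilon)$ to $[0,1]$.
\end{proof}

\begin{lemma}[Shortening the interval]\label{lem:shorten}
There is a structural $\sigma_1\in(0,1/8)$ with the following property. Suppose that $0<\varepsilon\le\sigma_1$ and
\[
 T(I,4R)\le\sigma_1\varepsilon\ell,\qquad\int_{B_{2R}\cap\{z<\varepsilon\}}|\nabla u|^p\le\sigma_1V(R).
\]
Then there is an interval $I'\subset I$ with $|I'|=(1-\varepsilon/2)\ell$ and $T(I',R)\le C\ell$.
\end{lemma}
\begin{proof}
Normalize at the radius $R$. Put $h=1-z/\varepsilon$ and $\psi=z_-/\varepsilon$, so that $h-\psi=1-z_+/\varepsilon\le1$. For $\sigma_1$ small, the tail bound gives
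\begin{equation}\label{eq:psi}
 \En(z_-/\varepsilon;B_2\cap\{u\le t\})\le C\sigma_1^2t^{p+\gamma}\le\tfrac14\sigma t^{p+\gamma}\qquad(t>0).
\end{equation}
Since $\Gamma\le2|\nabla\log u|+|\nabla w|$ and $u^p|\nabla w|^p\le\omega|\nabla w|^2$, estimates \eqref{eq:log} and \eqref{eq:psi} yield
\[
 \mu(B_2\cap\{z<\varepsilon\})\le C\sigma_1+C\En(w;B_2\cap\{z<\varepsilon\})\le C\sigma_1+C\varepsilon^2\ell^2 .
\]
This is at most $\sigma$ for $\sigma_1$ small. Lemma~\ref{lem:density} with $t_*=0$ now gives
\[
 \En\bigl(w;B_1\cap\{u\le t\}\cap\{0<z<\varepsilon/2\}\bigr)\le C\varepsilon^2\ell^2t^{p+\gamma}\qquad(t>0).
\]
Let $I'$ be the part of $I$ that corresponds to $z\ge\varepsilon/2$. Since $T(I,1)\le C\ell$ by \eqref{eq:taildecay}, the assertion follows.
\end{proof}

\begin{lemma}[From energy to oscillation]\label{lem:pointwise}
There are structural $s_0,\alpha_0\in(0,1)$ and $C_1\ge1$ with the following property. Let the pair be normalized, and let $g=F(w)$, where $F$ is $1$-Lipschitz. Suppose that $t_*\ge0$ and
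\[
 \En(g;B_1\cap\{u\le t\})\le\tau^2t^{p+\gamma}\quad\text{for all }t>t_*.
\]
Then, for $0<s\le s_0$, the oscillation of $g$ on $D\cap B_s\cap\{\delta\ge C_1t_*^\beta\}$ is at most $C\tau^{2/(n+p)}s^{\alpha_0}$.
\end{lemma}
\begin{proof}
Let $x\in D\cap B_{1/2}$ satisfy $u(x)>t_*$. Put $d=\delta(x)$ and $B=B(x,d/2)$. On $B$, the function $u$ is comparable to $u(x)$, and $u^p|\nabla g|^p\le\omega|\nabla g|^2$. Hence
\[
 \int_B|\nabla g|^p\le C\tau^2u(x)^\gamma\le C\tau^2d^{\beta\gamma}.
\]
Let $o=\osc_Bg$. Since $|\nabla g|\le C/d$ on $B$, the function $g$ differs from its mean by at least $o/4$ on a subset of measure at least $c(od)^n$. The Poincar\'e inequality and \eqref{eq:range} give
\[
 o^{n+p}\le Cd^{p-n}\int_B|\nabla g|^p\le C\tau^2d^{\beta\gamma/2}.
\]
Join two points of the set in the statement by a uniform curve. If $s_0$ is small and $C_1$ is large, the curve lies in $B_{1/2}\cap\{u>t_*\}$ by \eqref{eq:power}. It is covered by a chain of balls of the above form with radii at most $Cs$, and with boundedly many balls of each dyadic size. Summation proves the lemma with $\alpha_0=\beta\gamma/(2n+2p)$.
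\end{proof}

Apply the lemma with $t_*=0$ to $g=(w-b)_+-(a-w)_+$. Since $w-g$ takes values in $I$, we obtain
\begin{equation}\label{eq:osc}
 T(I,R)\le|I|\quad\Longrightarrow\quad\osc_{D\cap B_{s_0R}}w\le C|I|^{2/(n+p)} .
\end{equation}

\subsection{H\"older continuity}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
We first find structural $\varepsilon,\vartheta,\rho\in(0,1)$ with the following property. If $T(I,R)\le\vartheta|I|$, then there is an interval $I'$ such that
\begin{equation}\label{eq:step}
 |I'|=(1-\varepsilon/2)|I|,\qquad T(I',\rho R)\le\vartheta|I'| .
\end{equation}

By \eqref{eq:grad}, there is a structural $\sigma'\le\sigma_1$ such that $\int_{B_2}|\nabla u|^p>2\sigma'$ for every normalized pair. Take $L$ and $e$ from Proposition~\ref{prop:poincare}, and normalize so that $R=2L$. By \eqref{eq:M}, $V(L)$ is bounded by a structural constant. Choose $\varepsilon\le\sigma_1$ so small that the bound \eqref{eq:chi} for $\chi_{\varepsilon,1/2}$ on $B_L$ is at most $e$. Then choose $\vartheta\le\varepsilon$ so small that \eqref{eq:taildecay} gives $T(I,4)\le\sigma_1\varepsilon\ell$.

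For at least one of the two choices of $z$,
\[
 \int_{B_2\cap\{z\ge1/2\}}|\nabla u|^p>\sigma' .
\]
For this choice, Proposition~\ref{prop:poincare} applied to $\chi_{\varepsilon,1/2}$ shows that $\int_{B_2\cap\{z\le\varepsilon\}}|\nabla u|^p\le\sigma_1$. Lemma~\ref{lem:shorten} gives an interval $I'$ of the required length with $T(I',1)\le C\ell$. By \eqref{eq:taildecay}, its tail is at most $\vartheta\ell/2\le\vartheta|I'|$ at a smaller structural radius. This proves \eqref{eq:step}.

Start from $I_0$ at the radius $R_0$ and iterate \eqref{eq:step}. By \eqref{eq:osc}, there is a structural $\alpha_1>0$ such that
\begin{equation}\label{eq:boundaryosc}
 \osc_{D\cap B_s}w\le\varpi_0(s/R_0)\qquad(0<s\le R_0),
\end{equation}
with $\varpi_0(t)=Ct^{\alpha_1}$.

In the setting of the theorem, \eqref{eq:boundaryosc} applies with $R_0=r$ and with any $\xi'\in\partial D\cap B(\xi,2r)$ as the origin. Let $d=|x-y|/r$. By \eqref{eq:bhp}, we may assume $d\le1/16$. If $\delta(x)\le2r\sqrt d$, both points lie in $B(\xi',4r\sqrt d)$, where $\xi'$ is a boundary point nearest to $x$. Otherwise $|\nabla w|\le C/\delta(x)$ on the segment from $x$ to $y$. In both cases
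\begin{equation}\label{eq:twopoint}
 |w(x)-w(y)|\le\varpi_0(4\sqrt d)+C\sqrt d .
\end{equation}
This proves \eqref{eq:holder}.
\end{proof}

\subsection{Continuity without the second-derivative estimate}
When Proposition~\ref{prop:poincare} is unavailable, we use a range of values that $w$ takes only on a set of small measure. Lemma~\ref{lem:density} then shows that, at a smaller scale, $w$ cannot cross this range away from a thin boundary layer.

\begin{proof}[Proof of Theorem~\ref{thm:modulus}]
Fix $\ell_1\in(0,1)$. We find $\vartheta,\varepsilon_*,\rho_*\in(0,1)$, depending only on $\ell_1,n,p,A$, with the following property. If $|I|\ge\ell_1$ and $T(I,R)\le\vartheta|I|$, then there is an interval $I'$ such that
\begin{equation}\label{eq:step2}
 |I'|\le(1-\varepsilon_*)|I|,\qquad T(I',\rho_*R)\le\vartheta|I'| .
\end{equation}
Starting from $I_0$, we then reach an interval of length less than $\ell_1$ in a number of steps that depends only on $\ell_1,n,p,A$. Since $\ell_1$ is arbitrary, \eqref{eq:osc} gives \eqref{eq:boundaryosc} with a structural function $\varpi_0$ that tends to zero at $0$. The theorem follows from \eqref{eq:twopoint}.

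Normalize so that $R=4$. By \eqref{eq:omega}, there is a structural integer $N$ with $\mu(B_2)\le N\sigma$. By \eqref{eq:power} and \eqref{eq:grad}, there is a structural $c_2>0$ such that
\begin{equation}\label{eq:eta}
 \int_{B_{2\rho}\cap\{\delta<c_2\rho\}}|\nabla u|^p\le\sigma_1V(\rho)\qquad(0<\rho\le1).
\end{equation}
Let $C_2$ be the structural constant in \eqref{eq:gosc} below. Put $\varepsilon_0=\sigma_1$. Given $\varepsilon_i$, choose $\rho_i\in(0,s_0/2)$ and then $t_i\in(0,1)$ so that
\[
 C_2\rho_i^{\alpha_0}<\varepsilon_i\ell_1/4,\qquad C_1t_i^\beta\le c_2\rho_i .
\]
Next choose $\varepsilon_{i+1}<\varepsilon_i/16$ so small that the bound \eqref{eq:chi} for $\chi_i=\chi_{\varepsilon_{i+1},\varepsilon_i/4}$ on $B_2$ is at most $\sigma t_i^{p+\gamma}/4$. Finally, using \eqref{eq:taildecay}, choose $\vartheta$ so small that $T(I,r)\le\sigma_1\varepsilon_N\ell$ for all $r\le4$.

Let $z=(b-w)/\ell$. There is an index $i<N$ with
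\[
 \mu(B_2\cap\{\varepsilon_{i+1}<z<\varepsilon_i\})\le\sigma .
\]
Write $\varepsilon=\varepsilon_i$ and $\rho=\rho_i$, and put $h=1-z/\varepsilon$ and $\psi=z_-/\varepsilon+\chi_i$. Then $h-\psi\le1$, and $h>\psi$ only where $\varepsilon_{i+1}<z<\varepsilon$. By \eqref{eq:psi} and the choice of $\varepsilon_{i+1}$, Lemma~\ref{lem:density} applies with $t_*=t_i$.

Let $g$ be the truncation of $w$ to $[b-\varepsilon\ell/2,\,b-\varepsilon\ell/4]$. On $\{\varepsilon/4<z<\varepsilon/2\}$ we have $\psi=0$ and $h>1/2$. Therefore $\En(g;B_1\cap\{u\le t\})\le Ct^{p+\gamma}$ for $t>t_i$. On the set $E=B_{2\rho}\cap\{\delta\ge c_2\rho\}$, Lemma~\ref{lem:pointwise} gives
\begin{equation}\label{eq:gosc}
 \osc_Eg\le C_2\rho^{\alpha_0}<\varepsilon\ell/4 .
\end{equation}
Thus either $z>\varepsilon/4$ throughout $E$, or $z<\varepsilon/2$ throughout $E$. In the second case, $1-z>\varepsilon/4$ on $E$.

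By \eqref{eq:eta}, Lemma~\ref{lem:shorten} applies at the radius $\rho$, with $\varepsilon/4$ in place of $\varepsilon$, to one of the functions $z$ and $1-z$. It gives an interval with $|I'|=(1-\varepsilon/8)\ell$ and $T(I',\rho)\le C\ell$. Now \eqref{eq:taildecay} yields \eqref{eq:step2}, with $\varepsilon_*=\varepsilon_N$ and $\rho_*$ sufficiently small.
\end{proof}

\subsection{Uniqueness consequences}

\begin{corollary}[Uniqueness of Martin functions]\label{cor:martin}
Let $D$ and $p$ be as in Theorem~\ref{thm:modulus}, and let $u,v$ be positive and $p$-harmonic in $D$. Then $u/v$ is constant in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item The domain is unbounded, and $u,v$ vanish continuously on $\partial D$.
\item The domain is bounded, $p=n$, and $u,v$ vanish continuously on $\partial D\setminus\{\xi\}$ for some $\xi\in\partial D$.
\end{enumerate}
\end{corollary}
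\begin{proof}
For (i), let $r\to\infty$ in Theorem~\ref{thm:modulus}. For (ii), apply an inversion centered at $\xi$. It preserves $n$-harmonic functions and maps $D$ onto an unbounded uniform domain \cite{Va85}. For $p=n$, capacity density is equivalent to uniform perfectness of the complement in $\R^n\cup\{\infty\}$, which is M\"obius invariant \cite{JV96}. Hence (i) applies.
\end{proof}

\section{Limits of the argument}\label{sec:limits}

We prove nothing about quotients when $p<2$ or when \eqref{eq:range} fails. That condition enters in the Sobolev inequality \eqref{eq:sobolev}, in Step~1 of Proposition~\ref{prop:poincare}, in \eqref{eq:taildecay}, and in Lemma~\ref{lem:pointwise}.

For $n\ge4$ and $p>4$ we obtain a modulus of continuity, but not a H\"older exponent. The only missing step is Step~3 of Proposition~\ref{prop:poincare}, where the argument for $n\le3$ uses just $u\in W^{2,1}_{\mathrm{loc}}$. Thus Theorem~\ref{thm:holder} holds for every pair $(n,p)$ in the range \eqref{eq:range} for which all $p$-harmonic functions have locally integrable second derivatives.

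\end{document}
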